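# Posets whose cover graphs exclude a minor have bounded Boolean dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A poset has Boolean dimension at most $d$ if its order relation can be read off from the relative positions of two elements in $d$ linear orders. We show that Boolean dimension is bounded for posets whose cover graphs lie in any fixed proper minor-closed class. This answers a question of Joret, Micek, Pilipczuk and Walczak. The proof uses left and right depth-first searches of plane digraphs, and shows that they still control reachability in the presence of vortices and handles.

## Introduction

### 0.1 Motivation and summary

A connected planar string diagram has two extreme height orders, its left and right normal forms. Delpeuch and Vicary [DV] use them to decide equivalence of diagrams, and they record the remaining information, the nesting of components inside faces, in a tree. A similar division of labour appears here in a different problem: describing which vertices of a digraph reach which others by a bounded number of linear orders.

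For a poset, the least number of orders needed is its *Boolean dimension*. Nešetřil and Pudlák [NP] asked in 1989 whether it is bounded for planar posets. Joret, Micek, Pilipczuk and Walczak [JMPW] suggested that it could even be bounded whenever the cover graphs exclude a fixed minor. We prove this.

- For every graph $H$, posets with $H$-minor-free cover graphs have bounded Boolean dimension (Theorem 7.2).
- The main steps treat a disc with a vortex (Theorem 5.5) and a surface with several vortices (Theorem 6.2).
- The result contains the question of Nešetřil and Pudlák as a special case. It also gives reachability labels of $O(\log n)$ bits for minor-free digraphs (Corollary 7.3).

One difficulty recurs throughout. Separator arguments express reachability through comparisons $\alpha(u)<\beta(v)$ between two *different* functions. These suffice for short labels, but not for Boolean dimension, which is unbounded for interval orders. Vortices produce such comparisons, since a path can enter and leave a vortex arbitrarily often. We use left and right depth-first searches to replace them by comparisons within a single order.

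### 0.2 Related work

Boolean dimension was known to be bounded for cover graphs of bounded treewidth [FMM] and for posets of bounded cliquewidth [JMPW]. The closest result is that of Blake, Micek and Trotter [BMT]: it is at most 10 when the cover graph is planar and there is a unique minimal element. Thorup [Th] gave reachability labels of $O(\log^2 n)$ bits for planar digraphs, and Holm, Rotenberg and Thorup [HRT] gave a linear-space oracle.

Several of our tools have precedents. Two extreme orders describe reachability in planar $st$-graphs, as observed by Kameda [Ka]. Leftmost and rightmost paths, the regions they enclose, and the vertices at which they turn inwards are central to [BMT]. Our Lemma 3.2 and our cones adapt those notions, and the first half of Lemma 4.2 is a variant of a theorem of Trotter and Moore [TM]. The layering is Thorup's. Delaying a substitution by a few levels resembles the delayed decompositions of [BT].

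Our two searches resemble the normal forms of [DV]. Apart from classical graph theory, we rely only on two results about twin-width (Theorem 1.8) and on the graph minor structure theorem (Theorem 7.1).

### 0.3 Outline

Section 1 develops closure properties of Boolean dimension. Section 2 studies reachability along the boundary of a disc, and Section 3 introduces the two searches. Section 4 treats plane digraphs, in a strengthened form needed for clique-sums. Sections 5 and 6 add vortices and handles, and Section 7 assembles the pieces.

## 1. Relations of bounded dimension

All structures are finite. We fix an integer $k$, and *bounded* means bounded by a function of $k$ alone. We write $u\to v$ when there is a directed path, or *dipath*, from $u$ to $v$, possibly of length zero. A vertex of a rooted tree counts as its own ancestor.

### 1.1 Small relations

**Definition 1.1.** The *dimension* of a binary relation $R$ on $Z$ is the least $d\ge1$ for which there are linear orders $<_1,\dots,<_d$ on $Z$ such that, for distinct $x,y$, the truth of $xRy$ is a function of the $d$ bits $[x<_iy]$. We call $R$ *small* if its dimension is bounded. We call it *small across* if it is small as a relation from one copy of $Z$ to a disjoint second copy.

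For a partial order, this dimension agrees with Boolean dimension up to an additive constant.

**Lemma 1.2.** *Unary conditions $x\in X$ are small. Smallness is preserved by converses, bounded Boolean combinations, and pullback along partial maps. In particular, small relations are small across.*

*Proof.* Fix an order. The condition $x\in X$ is decided by three orders: $X$ followed by its complement, the complement followed by $X$, and $X$ reversed followed by its complement.

For a pullback, order elements by their images and break ties arbitrarily. One more order, with ties broken oppositely, detects equal images. For equal images the truth value is a unary condition. The other claims are immediate. ∎

**Lemma 1.3.** *Let $R$ be small across and let $\alpha,\beta:C\to Z$. Suppose $C$ has a bounded colouring such that the relation $\alpha(c)\,R\,\beta(c')$ is small on each colour class. Then this relation is small on $C$.*

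*Proof.* Between two different classes it is a pullback of the two-copy version of $R$. ∎

**Lemma 1.4 (substitution).** *Let ${\sim_0}\supseteq{\sim_1}\supseteq\cdots$ be equivalence relations on $Z$. For each $i$, let $R_i$ be a small relation that is contained in ${\sim_i}\setminus{\sim_{i+1}}$ and is invariant under $\sim_{i+1}$ in each argument. Then $\bigcup_iR_i$ is small. In particular, any union of small relations on pairwise disjoint sets is small.*

*Proof.* We may assume that the first equivalence is total, that the last is equality, and that every $R_i$ uses $d$ orders. Choose a representative of each class. For distinct $x,y$, let $i$ be the last index with $x\sim_iy$. Compare the representatives of their $\sim_{i+1}$-classes in the $j$th order for $R_i$. This defines $d$ lexicographic linear orders.

For each of the $2^d$ entries of a truth table, add a copy of the first order, reversed at those $i$ for which that entry of the table of $R_i$ is 1. These orders reveal the table to be applied.

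For the last claim, let $\sim_i$ have one class containing the $i$th and all later sets, and singleton classes otherwise. ∎

### 1.2 Twin-width

Disjoint sets $P,Q$ are *homogeneous* if $R$ is constant on $P\times Q$ and on $Q\times P$. The relation has *twin-width* at most $d$ if one can pass from $\{Z\}$ to the partition into singletons, splitting one part in two at a time, so that each part is always inhomogeneous to at most $d$ others.

For $R\subseteq U\times V$ with $U,V\subseteq Z$, say that $y$ *splits* $X$ if $y\in V$ distinguishes two elements of $X\cap U$, or $y\in U$ distinguishes two elements of $X\cap V$.

**Lemma 1.5.** *Consider a rooted tree of subsets of $Z$, with root $Z$, in which each inner node is partitioned by at most three children. Suppose that:*

1. *no two distinct elements of a leaf are related;*
2. *$R\cap(X_1\times X_2)$ is small for all distinct siblings $X_1,X_2$;*
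3. *for each inner node $X$, the elements outside $X$ that split it have boundedly many distinct least common ancestors with $X$.*

*Then $R$ is small.*

*Proof.* Colour the inner nodes greedily from the root, so that each differs from the ancestors named in (3). Fix a colour. It suffices to treat the pairs whose least common ancestor $X$ has this colour.

Partition $X$ into *blocks*: its maximal proper descendants of that colour, and singletons. A block in one child of $X$ is not split by any element of another child. So between different children, $R$ is the restriction to $U\times V$ of a relation on blocks. That relation is small by (2) and Lemma 1.2. Apply Lemma 1.4 to the nested nodes of the fixed colour. ∎

**Theorem 1.6.** *Relations of bounded twin-width are small.*

*Proof.* Let the width be $d$. The tree of parts satisfies (1) and (3), with $U=V=Z$. So it remains to treat $R\subseteq U\times V$ where $U,V$ are disjoint and the sequence starts from $\{U,V\}$. Call their elements rows and columns.

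Let $a$ be the largest number of parts on which a single row is nonconstant at a single time. Define $b$ likewise for columns. Then $a,b\le d$, and we induct on $a+b$. If $a=0$ or $b=0$, the relation is a Boolean combination of unary conditions.

A row $u$ is *alive* while it is nonconstant on some part. Let $Q(u)$ be such a part at the last time $u$ is alive. Define $P(v)$ likewise for columns. For a row part $P$ and a column part $Q$ at time $t$, put
$$X_t(P,Q)=\{u\in P\text{ alive}:Q(u)\subseteq Q\}\cup\{v\in Q\text{ alive}:P(v)\subseteq P\}.$$
This set is empty unless $P,Q$ are inhomogeneous.

These sets form a tree. The children of the root are $X_0(U,V)$, a leaf of constant rows and a leaf of constant columns. When $Q$ splits into $Q_1,Q_2$, the node $X_t(P,Q)$ splits into $X_{t+1}(P,Q_1)$, $X_{t+1}(P,Q_2)$ and a leaf of rows that die. Splitting $P$ is symmetric.

We check (2) for a split of $Q$. Dying rows are constant on $Q_1$ and on $Q_2$. Now take a row $u$ of $X_{t+1}(P,Q_1)$. Whenever it is nonconstant on a part inside $Q_2$, it is also nonconstant on the part containing $Q(u)\subseteq Q_1$. So restricting to these rows and to the columns of $X_{t+1}(P,Q_2)$ lowers $a$, without increasing $b$ or $d$. Induction applies.

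We check (3). A column splitting $X_t(P,Q)$ is alive. It lies in some $X_t(P',Q')$ with $Q'$ inhomogeneous to $P$, and $P'$ inhomogeneous to $Q'$. There are at most $d^2$ such nodes, and rows are symmetric. Lemma 1.5 completes the proof. ∎

### 1.3 Tame relations

**Definition 1.7.** A relation on a linearly ordered set is *tame* if, for some bounded $m$, it has no *$m$-grid*. An $m$-grid consists of intervals $I_1<\dots<I_m$ and $J_1<\dots<J_m$ such that every submatrix $I_a\times J_b$ has at least $m$ distinct rows.

A $2m$-grid contains a *separated* $m$-grid, in which all the $I_a$ lie on one side of all the $J_b$. So it suffices to exclude separated grids. Tameness survives inserting isolated points, and moving or reversing boundedly many intervals.

Monotone partial functions are tame. So are *noncrossing* relations, in which no two pairs have four distinct interleaved ends. So are noncrossing partitions, in which no two classes interleave.

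Ordered binary structures have bounded twin-width exactly when their grids are bounded [BGOSTT]. First-order transductions preserve bounded twin-width [BKTW]. Together these give the following.

**Theorem 1.8** [BKTW, BGOSTT]. *A relation defined by a first-order formula of bounded size from the order, tame relations and arbitrary unary predicates is tame and has bounded twin-width.*

In particular, tame relations are small. We use Theorem 1.8 without further mention.

**Lemma 1.9.**

(a) *A relation that holds only within the classes of a noncrossing partition, and is tame on each class, is tame.*

(b) *Let $\tau$ be tame and let $\alpha,\beta:C\to Z$. If the pairs $(\alpha(c),\beta(c))$ are noncrossing, or form a chain in the product order, then $\tau(\alpha(c),\beta(c'))$ is small.*

*Proof.* (a) In a separated grid, a related pair in $I_1\times J_1$ interleaves with every related pair in $I_a\times J_b$ for $a,b>1$. All these pairs therefore lie in one class, which then has a large grid.

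(b) The pairs split into boundedly many sets, in each of which one coordinate is a tame function of the other. For noncrossing pairs, this follows from the 2-degeneracy of outerplanar graphs. In a chain, every pair is the first to use one of its coordinates. On each such set the relation is a pullback of a tame relation. Apply Lemma 1.3. ∎

### 1.4 Links and layers

From now on $G$ is an acyclic digraph with a *host* $\hat G$. This is an undirected graph on the same vertices that contains an edge for every arc. The extra edges do not affect reachability.

**Definition 1.10.** A *link* is an ordered pair $c=(c^+,c^-)$ of vertices that are equal or adjacent in $\hat G$. A relation $R$ on vertices is *good* if the relation $c^+R\,c'^-$ on links $c,c'$ is small.

Good relations are small. They include the unary conditions and are closed under converses and bounded Boolean combinations.

The *contour* of a rooted tree $T$ in a plane host is the sequence of events met in one walk around $T$. The events are the first visit to a vertex, the last visit to a vertex, and the passing of a half-edge not in $T$. We identify a vertex with its first visit. Grouping events by vertex gives a noncrossing partition. Hence ancestry and the order of last visits are tame.

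**Lemma 1.11.**

(a) *Good relations pull back to good relations along contractions of the host.*

(b) *Let $V_1,V_2,\dots$ be disjoint vertex sets whose adjacency graph has bounded chromatic number. If each $R_i$ is good on $\hat G[V_i]$, then $\bigcup_i R_i$ is good.*

(c) *In a plane host, a relation on the vertices of a tree $T$ that is tame in the contour is good.*

*Proof.* (a) Contractions map links to links.

(b) The union is small by Lemma 1.4. Properly colour the sets $V_i$, and give all other vertices one extra colour. Colour a link by the colours of its ends. If both ends lie in one $V_i$, the relation on the colour class is a disjoint union of small relations. Otherwise it is empty. Apply Lemma 1.3.

(c) By (b) we may discard vertices outside $T$. The parent function is tame, which handles links along tree edges. The other edges give noncrossing pairs of half-edges, so Lemma 1.9(b) applies. ∎

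Suppose $\hat G$ is connected and $L_0$ is a nonempty set closed under successors. We define further *layers* as follows. For $i\ge1$, consider the host neighbours of $L_{<i}$ that lie outside it. Let $L_i$ consist of the vertices outside $L_{<i}$ that reach such a neighbour if $i$ is odd, or are reached from one if $i$ is even. An immediate induction gives:

**Lemma 1.12.** *The set $L_{\le i}$ is closed under successors for even $i$, and under predecessors for odd $i$. Host edges join equal or consecutive layers, and arcs between layers go from odd to even. Hence every dipath lies in two consecutive layers. For $i\ge 1$, each vertex of $L_i$ is joined to a neighbour of $L_{i-1}$ by a dipath inside $L_i$.* ∎

## 2. Reachability along a boundary

**Definition 2.1.** In a *disc digraph*, the host is the union of two graphs. The first, $\hat G_0$, is drawn in a closed disc. The second, the *vortex*, is a graph on the boundary vertices, which are linearly ordered along the boundary.

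Each boundary vertex $p$ has a *bag* $W_p\ni p$ of at most $k$ boundary vertices. The bags form a path-decomposition of the vortex. We write $G_0$ for the part of $G$ drawn in the disc.

A vortex edge $ab$ with $a\le p\le b$ has an end in $W_p$. With the Jordan curve theorem this gives the following separation property.

**(S)** *If a connected subgraph $Q$ of $\hat G_0$ contains boundary vertices $a\le b$, then every path from a boundary vertex in $[a,b]$ to one outside $[a,b]$ meets $Q\cup W_a\cup W_b$.*

If $x\in W_p$ and $q$ lies between $x$ and $p$, then $x\in W_q$. Hence the function taking $p$ to the $j$th vertex of $W_p$ is tame.

**Lemma 2.2.** *Let $I,J$ be disjoint boundary intervals. Among more than $2k$ disjoint paths of $\hat G$ from $I$ to $J$, each meeting $I\cup J$ only at its ends, one lies in $\hat G_0$.*

*Proof.* Cut the paths at their boundary vertices. The pieces in $\hat G_0$ are noncrossing chords of the disc. Suppose that no chord joins $I$ to $J$. Let $K_1,K_2$ be the two boundary arcs between $I$ and $J$.

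If a chord joins $K_1$ to $K_2$, call its ends $p,q$. Otherwise let $p$ be the farthest point of $K_1$ joined to $I$ by a chord, or the corresponding end of $I$ if there is none. Define $q$ likewise for $K_2$. In both cases no chord joins the two open arcs between $p$ and $q$. So every path meets $W_p\cup W_q$, a contradiction. ∎

**Proposition 2.3.** *In a disc digraph, reachability between boundary vertices is tame.*

*Proof.* Take intervals $I_1<I_2<I_3<J_1<J_2<J_3$ from a large separated grid. The other arrangement is symmetric.

Suppose $G_0$ had no dipath from $I_1$ to $J_1$. By Lemma 2.2 and Menger's theorem, at most $2k$ vertices would meet all dipaths from $I_1$ to $J_1$. Then $I_1\times J_1$ would have at most $2^{2k}$ distinct rows.

So $G_0$ has a dipath from $I_1$ to $J_1$, and similarly one from $I_3$ to $J_3$. They meet at a vertex $z$. Apply (S) to the union of their parts before $z$, and to the union of their parts after $z$. If $s\in I_2$ reaches $t\in J_2$, it follows that it does so through $z$ or through one of four fixed bags. So $I_2\times J_2$ has at most $2^{4k+1}$ distinct rows. ∎

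**Corollary 2.4.** *Let $v_1,\dots,v_n$ be vertices of a digraph drawn in a disc, with repetitions allowed. Suppose they can be joined to boundary points, in this order, by curves that cross neither each other nor the digraph. Then the relation $v_a\to v_b$ on indices is tame.*

*Proof.* Replace each curve by an incoming and an outgoing arc, with new boundary ends. ∎

## 3. Left and right searches

### 3.1 The two searches

**Lemma 3.1.** *In a plane acyclic digraph with one source, one sink and at least one arc, every face is bounded by two dipaths with common ends.*

*Proof.* This is standard. Call a corner a switch if its two arcs both enter or both leave the vertex. Each face has at least two switches. Each vertex other than the source and sink has at least two other corners. With $n$ vertices, $m$ arcs and $f$ faces, we get $2m\ge2f+2(n-2)=2m$. So each face has exactly two switches. ∎

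Let $K$ be a plane acyclic digraph whose only source $r$ is on the outer face. The *left search* is the depth-first search that starts at an outer corner of $r$. At each vertex it scans the arcs from left to right, relative to the arc by which it entered. The *right search* is its mirror image. Their trees are $T_L$ and $T_R$. Write $v\sqsubseteq u$ if $v$ finishes no later than $u$ in both searches. This holds whenever $u\to v$.

For a string diagram with one top vertex and one bottom vertex, the reversed finishing orders are the height orders of the two normal forms of [DV]. The next lemma describes what these orders see in general.

Let $H_v$ be the subgraph induced by the vertices that reach $v$. By Lemma 3.1, its outer face is bounded by two dipaths from $r$ to a vertex $z(v)$. We put $z(r)=r$. Call $v$ *exposed* if $z(v)=v$.

**Lemma 3.2.**

(a) *Every vertex on the outer boundary of $H_v$ is an ancestor of $v$ in $T_L$ or in $T_R$.*

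(b) *If $u$ lies in the open outer face of $H_v$, then $v\not\sqsubseteq u$.*

(c) *The vertex $z(v)$ is exposed. For exposed $z\ne v$, we have $z(v)=z$ exactly when $z\to v$ and $v$ lies in a bounded face of $H_z$.*

(d) *If $u,v$ are exposed and $u$ lies in a bounded face of $H_v$, then $v\sqsubseteq u$.*

*Proof.* No arc enters $H_v$ from outside. So the left search follows the left boundary path to $z(v)$, making detours only into the outer face. It then discovers $v$ before finishing $z(v)$. The right search is symmetric, which proves (a).

For (b), a dipath from $r$ to $u$ leaves $H_v$ at an outer corner. One of the searches scans that arc, and so finishes $u$, before it finishes $v$.

For (c), $H_{z(v)}$ lies in $H_v$ and contains its outer boundary. So the two graphs have the same outer face. This gives the first assertion and the forward implication. Conversely, suppose $z\to v$ and $v$ lies in a bounded face of $H_z$. Every vertex of $H_v\setminus H_z$ reaches $v$ while avoiding $H_z$, so it lies in that face. Again the outer faces agree.

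For (d), the vertex $u$ is undiscovered when either search discovers $v$. By (c), it is not reachable from $v$. So it finishes later than $v$. ∎

### 3.2 Paths from the boundary

We normalize a disc digraph as follows. Add isolated boundary vertices $r_0,r_1$ at the start and $r_2$ at the end. Add the boundary cycle to $\hat G_0$, and add further edges avoiding $r_0$ to make $\hat G_0$ connected. Take the layers of $G_0$ in $\hat G_0$, starting from $L_0=\{r_0\}$. The original vertices lie in layers $i\ge2$.

A *cell* of level $i\ge1$ is a component of $\hat G_0-L_{<i}$. Its boundary vertices form its *shore*. Since $L_{<i}$ is connected and contains $r_0$, the shore is an interval. Its ends lie in $L_i$.

Let $D$ be a cell of even level $i$ with nonempty shore, and let $A=D\cap L_i$. Delete the other cells, contract $L_{<i}$ to a vertex $r$, and add auxiliary arcs from $r$ to all its neighbours. Then $G_0[A+r]$ has the single source $r$, on the outer face. We name its two searches so that the contour of $T_L$ meets the shore in increasing order.

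Give each shore vertex in $A$ an extra half-edge pointing out of the disc. Call a half-edge *outer* if it points into the outer face of $G_0[A+r]$. The *left structure* of $D$ is the shore followed by the contour of $T_L$. The following relations are tame in it:

1. reachability in $G$ between shore vertices, by Proposition 2.3;
2. reachability in $G_0[D\setminus A]$ among shore vertices and the far ends of half-edges leaving $A$, by Corollary 2.4;
3. reachability in $G_0[A]$ among the vertices carrying outer half-edges, by Corollary 2.4;
4. the map from shore vertices in $A$ to their extra half-edges, which is monotone.

In (2) and (3), vertices are represented by their half-edges. We may include the rest of the boundary order alongside the shore, so that all bags are present. The right structure is symmetric.

Let $\mathrm{In}(v)$ be the set of boundary vertices that reach $v$ in $G_0$. Define $\mathrm{Out}(v)$ dually. For boundary vertices, write $s\approx t$ if they lie in the same layer $L_j$ and in the same cell of level $j$. This is a noncrossing partition.

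**Proposition 3.3.** *After inserting points into the boundary order, there are a tame relation $N$ and partially defined parameters $a(v),b(v),v^L,v^R$ such that*
$$\mathrm{In}(v)=\{t\in[a(v),b(v)]:t\approx a(v)\}\ \cup\ \{t:tNv^L\}\ \cup\ \{t:tNv^R\}.$$
*The same holds for $\mathrm{Out}$, with the parities of the layers exchanged.*

*Proof.* Let $v\in L_j\cup L_{j+1}$ with $j$ odd. Let $a(v),b(v)$ be the extremes of $\mathrm{In}(v)\cap L_j$. Dipaths from these two vertices to $v$ avoid $L_{<j}$, so $a(v)\approx b(v)$.

Take a boundary vertex $t\in L_j$ between them. It has a dipath to a neighbour of $L_{<j}$, and this path continues within $L_{<j}$ to $r_0$. The dipath must meet one of the two paths to $v$, so $t\in\mathrm{In}(v)$. This gives the first term, which is all of $\mathrm{In}(v)$ when $v\in L_j$.

Now let $v\in L_i$ with $i=j+1$, and let $D$ be its cell of level $i$. The rest of $\mathrm{In}(v)$ lies in the shore of $D$. Declare $tNv^L$ when $t$ lies in that shore and has a dipath in $G_0$ which meets $A$ only in its last vertex, that vertex being a $T_L$-ancestor of $v$. Define $tNv^R$ likewise.

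The first vertex in $A$ of any dipath in $G_0$ from the shore to $v$ lies on the outer boundary of $H_v$. So Lemma 3.2(a) gives the formula.

For a single cell, $N$ is tame by (2) and (4). Insert the points $v^L$, then the points $v^R$, in their contour orders just after the first shore vertex. Together with the shore vertices in $L_i\cup L_{i+1}$, they form one class of a noncrossing partition. Apply Lemma 1.9(a). ∎

## 4. Plane digraphs

In this section the host is plane.

**Lemma 4.1.** *Let $T$ be an out-tree in $G$. Relate $u\notin T$ to $v\in T$ when some dipath from $u$ first meets $T$ at an ancestor of $v$. This relation $M_T$ is good.*

*Proof.* Cut the sphere along $T$, keeping only the arcs whose tails lie outside $T$. This gives a disc whose boundary is the contour. For an event $e$, let $J(e)\ni e$ be the interval between the first and last visits to its vertex. Then $uM_Tv$ means that $v\in J(e)$ for some $e\in\mathrm{Out}(u)$.

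Apply Proposition 3.3. The last two terms give tame conditions on $v$ and one parameter of $u$. For the first term, with ends $a,b$, there are two cases.

- If $v\in[a,b]$, ask separately for $e\in[a,v]$ and for $e\in[v,b]$. Each is again such a condition.
- If $v\notin[a,b]$, it suffices to compare $v$ with the two extreme endpoints of the intervals $J(e)$.

So $M_T$ is small across.

Colour links according to which ends lie in $T$. Only the class with $c^+\notin T$ and $c^-\in T$ contains related pairs. These links are half-edges of the contour, and the relation between them is tame by Corollary 2.4. Apply Lemma 1.3. ∎

**Lemma 4.2.** *Let $K$ be the set of vertices reachable from a source $r$ on the outer face of $G[K]$, and compute $z$ in $G[K]$. The relation "$v\in K$ and $u\to z(v)$" is good.*

*Proof.* By Lemma 3.2(c), the fibres of $z$ are connected, and no unexposed vertex reaches an exposed one. Contract the fibres in the host and delete the unexposed vertices from $G$. By Lemma 1.11(a), we may then assume that all of $K$ is exposed.

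*The case $u\in K$.* We build a tree of *regions*, each connected and closed under successors. The root region is $K$. In each region $X$ we choose a vertex $t_X$. We let $C_X$ be the set of vertices of $X$ that reach $t_X$, and take the components of $G[X\setminus C_X]$ as the children of $X$.

At the root, $t_X$ is the vertex that finishes first in the left search. For a region $X$ with parent $Y$, it is the first to finish among the vertices of $X$ reachable from $C_Y$.

We claim that $t_X$ lies in no bounded face of $H_v$ with $v\in X$. Otherwise $v$ finishes before $t_X$, by Lemma 3.2(d). So $X$ has a parent $Y$, and $v$ is not reachable from $C_Y$. Then $C_Y$, together with a dipath from it to $t_X$, is connected and avoids $H_v$. So $t_Y$ lies in the same bounded face, contrary to the claim for $Y$.

For $u\in C_X$ it follows that
$$u\to v\iff v\sqsubseteq u\ \text{ and }\ v\in X.$$
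Indeed, suppose that the right side holds and $u\notin H_v$. By Lemma 3.2(b), $u$ lies in a bounded face of $H_v$. Then so does $t_X$, contradicting the claim.

The relation $\sqsubseteq$ is good by Lemma 1.11(c). The sets $C_X$ are connected, and each is adjacent to the set of the parent region. After they are contracted, the condition $v\in X$ becomes ancestry in a tree of the host. So it is good too.

*The case $u\notin K$.* Rank the vertices $w\in K$ by the earliest left finishing time of a vertex reachable from $w$, breaking ties in a fixed way. Among the vertices at which dipaths from $u$ first meet $K$, let $w(u)$ have least rank. Put $w(u)=u$ on $K$. The fibres of $w$ are connected, so $w(u)\to v$ is good by the first case.

We claim that $u\to v$ exactly when $uM_{T_L}v$, or $uM_{T_R}v$, or $w(u)\to v$. Each alternative implies $u\to v$. Conversely, let $u\to v$.

If $u$ lies in the outer face of $H_v$, Lemma 3.2(a) gives one of the first two alternatives. Otherwise $w(u)$ lies on $H_v$ or in a bounded face of it. By its rank, $w(u)$ reaches a vertex that finishes no later than $v$. By Lemma 3.2(d), that vertex is in no bounded face of $H_v$. So $w(u)$ reaches $H_v$, and hence $v$. ∎

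It remains to record how the unexposed vertices are nested.

**Theorem 4.3.** *Reachability is good for plane hosts.*

*Proof.* Add an isolated vertex $r_0$, make the host connected, and take layers from $\{r_0\}$. By Lemmas 1.12 and 1.11(b), and by symmetry under reversal of arcs, it suffices to treat the dipaths in $L_i\cup L_{i+1}$ that end in $L_i$, for one even $i$.

Delete the later layers, contract $L_{<i}$ to $r$, and add arcs from $r$ to its neighbours. Draw the graph with $r$ on the outer face. We must show that $u\to v$ is good for $v$ in the set $A$ of vertices reachable from $r$.

*Cones.* The *cone* of level 0 is $A$, with root $r$. Given a cone $K$, compute $z=z_K$ in $G[K]$. Its children are the fibres $z_K^{-1}(\rho)$ with at least two elements, rooted at $\rho$.

For a child $K'$ with root $\rho$, write $H_\rho$ for the graph computed in its parent. By Lemma 3.2(c), $K'-\rho$ is closed under successors and lies in bounded faces of $H_\rho$. In particular $\rho$ is on the outer face of $G[K']$, so the construction can be repeated.

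No vertex $w\in A\setminus K'$ lies in a bounded face of $G[K']$. Indeed, a dipath from $r$ to $w$ would meet $K'$, so $\rho\to w$. Lemma 3.2(c) would then give $w\in K'$.

Let $\bar K'$ consist of $K'$ and the vertices in its bounded faces. At levels at most 0, use the whole vertex set instead. These *filled cones* are connected in the host. They are disjoint at each level and nested across levels.

*One level.* For a cone $K$ with root $\rho$, define
$$R_K=\{(u,v):v\in K,\ u\to z_K(v),\ u\not\to\rho\}.$$
Every pair $u\to v$ with $v\in A$ and $u\ne r$ belongs to some $R_K$: take the deepest cone containing $v$ whose root $u$ does not reach.

The relation $R_K$ is supported on the set $V_K$ of vertices that reach $K$ but not $\rho$. It is good there, by Lemma 4.2 applied to $G[V_K+\rho]$. At positive levels, everything reachable from a vertex of $V_K$ lies in a bounded face of $H_\rho$. In particular, $V_K$ and its host neighbours lie in the filled parent of $K$.

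The sets $V_K$ at one level are disjoint. Indeed, suppose $u\in V_K\cap V_{K'}$, where the roots are $\rho,\rho'$. The two cones then have the same parent. Some vertex of $K'$ lies in a bounded face of $H_\rho$, so $\rho'$ lies on $H_\rho$ or in that face. Hence $\rho\sqsubseteq\rho'$ by Lemma 3.2(d). By symmetry $\rho=\rho'$.

Let $R_j$ be the union of the $R_K$ of level $j$. It is good, by Lemma 1.11(b) applied to the connected components of the sets $V_K$, whose adjacency graph is planar.

*All levels.* Let $\kappa$ contract each filled cone of level $j+2$ onto its root, and put $R_j^*(u,v)=R_j(\kappa u,\kappa v)$. This relation is good. Vertices in these filled cones reach no exposed vertex of a level-$j$ cone. Also $z_K(\kappa v)=z_K(v)$ for $v$ in a level-$j$ cone $K$. So $R_j^*$ agrees with $R_j$ when $v\in A$.

For links, let $c\sim_jc'$ mean that $c=c'$, or that all four ends lie in one filled cone of level $j$. On distinct links, $R_j^*$ is contained in ${\sim_{j-1}}\setminus{\sim_{j+2}}$ and is invariant under $\sim_{j+2}$. Apply Lemma 1.4 to each residue of $j$ modulo 3. ∎

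## 5. Extension to vortices

Throughout this section $G$ is a disc digraph, normalized as in Section 3.2.

**Lemma 5.1.** *Let $a\le b$ belong to $\mathrm{In}(v)$. Suppose that a dipath starts at a boundary vertex outside $[a,b]$, and that its first vertex in $\mathrm{In}(v)$ lies in $[a,b]$. Then it meets $W_a\cup W_b$.*

*Proof.* Before that vertex, the dipath avoids everything that reaches $v$ in $G_0$. So it enters that vertex by a vortex arc. If the tail of this arc is outside $[a,b]$, the arc meets $W_a\cup W_b$. Otherwise apply (S) to the union of two dipaths in $G_0$ from $a$ and $b$ to $v$. ∎

**Lemma 5.2.**

(a) *For boundary vertices $x$, the relation $x\to v$ is a bounded Boolean combination of unary conditions and conditions $\tau(x,\pi(v))$. Here $\tau$ is tame and $\pi$ is a parameter from Proposition 3.3.*

(b) *Reachability in $G$ is small across.*

*Proof.* (a) Write $a=a(v)$ and $b=b(v)$. Consider the first vertex in $\mathrm{In}(v)$ on a dipath from $x$ to $v$. By Proposition 3.3 and Lemma 5.1, $x\to v$ exactly when one of the following holds:

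- $x\to t$ for some $t$ with $tNv^L$ or $tNv^R$;
- $x\in[a,b]$, and $x\to t$ for some $t\approx a$ in $[a,x]$ or some $t\approx b$ in $[x,b]$;
- $x\to y\to v$ for some $y\in W_a\cup W_b$.

Once the position of $y$ in its bag is fixed, $y\to v$ is a unary condition on $v$. Now use Proposition 2.3.

(b) Theorem 4.3 handles dipaths in $G_0$. Suppose that $u\to v$ holds in $G$ but not in $G_0$. Then $\mathrm{Out}(u)$ and $\mathrm{In}(v)$ are nonempty and lie in disjoint connected subgraphs of $\hat G_0$. So one of them misses the interval spanned by the other.

By Lemma 5.1 or its dual, $u\to y\to v$ for some $y$ in the bag of an extreme element of $\mathrm{In}(v)$ or of $\mathrm{Out}(u)$. So $y$ is one of boundedly many functions of $v$ alone or of $u$ alone. Apply (a) or its dual. ∎

The next two lemmas concern a cell $D$ of even level $i$ with nonempty shore, and its set $A=D\cap L_i$.

**Lemma 5.3.** *There is a relation on $A$ that implies $u\to v$ and holds whenever a dipath inside $D$ leads from $u$ to $v$. It is good for every plane host of $G_0[A+r]$.*

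*Proof.* Include reachability in $G_0[A]$, using Theorem 4.3. For any remaining pair, $u$ reaches the shore in $G_0$ while avoiding $H_v$. So $u$ lies in the outer face of $H_v$. By Lemma 3.2(b) and symmetry, we may assume that $u$ finishes before $v$ in the left search.

For a time $\theta$ in this search, let $s=s(\theta)$ be the greatest shore vertex in $A$ that has finished by time $\theta$.

*Claim.* Let $P$ be a dipath inside $D$ that starts at a finished vertex or at a shore vertex $\le s$, and ends at an unfinished vertex of $A$. Then one of the following holds:

- $P$ meets $W_s$;
- $P$ has a subpath in $G_0$ from the shore to an unfinished $T_L$-ancestor $y$ of $s$, and this subpath meets $A$ only in $y$.

To prove this, let $y$ be the first vertex of $P$ that is an unfinished vertex of $A$ or a shore vertex greater than $s$. Let $P'$ be the maximal subpath in $G_0$ ending at $y$. The finished vertices are closed under successors in $G_0$, so $P'$ contains none of them. Thus $P'$ starts at a shore vertex $t$ and meets $A$ at most in $y$.

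If $t>s$, then $t$ is entered by a vortex arc from a vertex $\le s$. That arc meets $W_s$.

Otherwise $t<s$. Close the tree path from $r$ to $s$ by a curve outside the disc. Every vertex of $A$ strictly to its left finishes before $s$, because it is reached through an arc leaving the path on the left. No shore vertex greater than $s$ lies strictly to its left. So $P'$ meets the tree path, and it can do so only at $y$. This proves the claim.

Let $s_1$ be the value of $s$ when $u$ finishes, and let $s_2\ge s_1$ be its value just before $v$ finishes. Apply the claim at the first of these times. An unfinished ancestor of $s_1$ is then a proper ancestor of $u$, which $u$ cannot reach. So the dipath from $u$ to $v$ contains some $x\in W_{s_1}$.

If $x>s_2$, then $x\in W_{s_2}$. Otherwise apply the claim at the second time to the part of the dipath starting at $x$. An unfinished ancestor of $s_2$ is an ancestor of $v$. In either case,
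$$\exists x\in W_{s_1}:\quad u\to x\ \text{ and }\ \big(\exists x'\in W_{s_2}:x\to x'\to v\ \text{ or }\ \exists t:x\to t,\ tNv^L\big).$$

Conversely, this formula implies $u\to v$. The functions $s_1(u)$ and $s_2(v)$ are monotone in finishing time. Once positions in the bags are fixed, $u\to x$ and $x'\to v$ are unary conditions. So the formula is tame in the left structure, and Lemma 1.11(c) applies. ∎

For a link $c$ of $\hat G_0$, let its *level* be the lower layer of its two ends. Let $D(c)$ be the cell of that level containing it.

**Lemma 5.4.** *The links with $D(c)=D$ have a bounded colouring with the following property. On each class there is a small relation that implies $c^+\to c'^-$, and that holds whenever a dipath inside $D$ from $c^+$ to $c'^-$ meets the shore.*

*Proof.* Each of these links has an end in $A$. If both ends lie in $A$, use Lemma 5.3.

*The class with $c^+\in A$ and $c^-\notin A$.* The part of the dipath from its last shore vertex onwards lies in $G_0[D\setminus A]$. So we may restrict to the links for which $c^-$ is reached from the shore in that graph; the others get a separate colour. These links are outer half-edges.

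The dipath consists of a path in $G_0[A]$ to the shore, a path in $G$ between shore vertices, and a path in $G_0[D\setminus A]$. By (1)–(4) of Section 3.2, the existence of such a concatenation is tame in the left structure.

*The class with $c^+\notin A$ and $c^-\in A$.* First consider dipaths that avoid $A$ up to and including their first shore vertex. Give a separate colour to the links from which such a path starts. They are again outer half-edges. From its last shore vertex, the dipath enters $A$ on the outer face and stays in $A$. So (1)–(4) again give a tame relation.

Now consider dipaths that meet $A$ no later than they meet the shore. Take the subgraph of $G_0[A+r]$ on the vertices that reach the shore. Add a sink outside the disc, with arcs from the shore vertices in $A$.

By Lemma 3.1, each $u\in D\setminus A$ lies in a face of this graph bounded by two dipaths. The paths under consideration enter $A$ on one of them. For $h=1,2$, let $w_h(u)$ be the earliest vertex of the $h$th boundary dipath at which a dipath in $G_0$ from $u$ first meets $A$. Every path under consideration can be rerouted through $w_1(c^+)$ or $w_2(c^+)$.

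Extend $w_h$ by the identity on $A$. Its fibres are connected, so contracting them gives a plane host of $G_0[A+r]$. Pull back the relation of Lemma 5.3 along each $w_h$. ∎

**Theorem 5.5.** *Reachability is good for disc digraphs.*

*Proof.* By Lemmas 5.2(b) and 1.3, it suffices to treat the classes of a bounded colouring of the links.

The ends of a vortex edge lie in a common bag $W_p$. After fixing their positions in that bag, the relation on such links is the pullback of a tame relation along $c\mapsto p$.

Colour the other links by their level modulo 6, and by whether $D(c)$ has a shore. Theorem 4.3 handles dipaths in $G_0$. If $D(c)$ has no shore, these are the only dipaths within the class. Indeed, in $G_0$, even cells are closed under successors and odd cells under predecessors. So assume that there is a shore.

For a link $c$ of level $i$, consider $D(c)$ and the cell of level $i-1$ containing it. Let $O(c)$ be the one of even level and $I(c)$ the one of odd level. A dipath leaving $O(c)$ meets the bag of an end of its shore. The same holds for a dipath entering $I(c)$.

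Take $c,c'$ of the same colour. If $D(c)\ne D(c')$, every dipath from $c^+$ to $c'^-$ leaves $O(c)$ or enters $I(c')$. If $D(c)=D(c')$, the dipath does one of these things or stays in that cell. Lemma 5.4 and its dual cover the dipaths that stay, after refining the colouring and taking a disjoint union over cells.

By symmetry, it remains to show that the relation
$$c^+\to y(c)\to c'^-$$
is small. Here $y(c)$ has a fixed position in the bag of $e(c)$, and $e(c)$ is always the first, or always the last, vertex of the shore of $O(c)$.

The first arrow is a unary condition. By Lemma 5.2(a), the second reduces to conditions $\tau(e(c),\pi(c'^-))$ with $\tau$ tame. By Lemma 1.9(b), it suffices to split the pairs $(e(c),\pi(c^-))$ into boundedly many noncrossing families.

Pairs from different levels do not cross. A pair from level $i$ uses only vertices of $L_{\le i+1}$ and points inserted just after them. A pair from a level at least $i+6$ lies within a shore containing no such points.

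Now fix the level $i$. By the construction in Proposition 3.3, $\pi(c^-)$ lies in the shore of $O(c)$, inserted points included, with one exception described below. For these pairs there is no crossing: pairs in the same shore share $e(c)$, and different shores are disjoint.

The exception is that $i$ is even, $c^-\in L_i$, and $\pi$ is $a$ or $b$. Then $\pi(c^-)\in L_{i-1}$. The fibres of $\pi$ within $L_{i-1}$ are connected, since $\pi$ is constant along a dipath in $G_0$ from $\pi(w)$ to $w$. These fibres and the cells of level $i$ are pairwise disjoint connected sets. The fibre of $\pi(c^-)$ is adjacent to $O(c)$. So two pairs with four distinct ends are joined by disjoint paths in the disc, and they cannot cross. ∎

## 6. Extension to surfaces

We will cut a surface along dipaths, and must then restore the paths that cross a cut.

Let $G'$ be a disc digraph with some disjoint boundary intervals, called *sides*. Each side is traversed by a dipath of $G'_0$ and meets no vortex edge. We order each side along its dipath. Suppose $G'$ maps homomorphically to an acyclic digraph $G$. Write $p\prec q$ when the image of $p$ reaches the image of $q$.

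Let $\alpha_I(u)$ be the earliest vertex of the side $I$ at which a dipath from $u$ first meets the sides. Dually, let $\beta_J(v)$ be the latest vertex of $J$ at which a dipath to $v$ last meets the sides.

**Lemma 6.1.** *For distinct sides $I,J$, the relation $\alpha_I(u)\prec\beta_J(v)$ is good.*

*Proof.* Merge $I$ and $J$ into a linear order in which $p<q$ exactly when $p\prec q$, for $p\in I$ and $q\in J$. This shows that the relation is small across. By Lemma 1.3, we may restrict to the links for which $\alpha(c)=\alpha_I(c^+)$ and $\beta(c)=\beta_J(c^-)$ are both defined.

Choose witnessing dipaths $X(c)$ from $c^+$ to $\alpha(c)$, and $Y(c)$ from $\beta(c)$ to $c^-$. The function $\alpha_I$ is constant on $X(c)$, and $\beta_J$ is constant on $Y(c)$. By acyclicity of $G$,
$$\alpha(c)<\beta(c')\ \Longrightarrow\ X(c)\cap Y(c')=\emptyset.\tag{$*$}$$

Consider links $c_1,\dots,c_n$ with $\beta$ strictly increasing. Depending on the directions of $I$ and $J$ along the boundary, the pairs $(\beta(c_p),\alpha(c_p))$ pairwise interleave in one of two cases:

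- **(A)** when $\alpha$ is strictly increasing;
- **(B)** when $\alpha$ is strictly decreasing.

*Claim.* Such an interleaving sequence has bounded length, provided in case (A) that $\alpha(c_p)<\beta(c_q)$ for all $p<q$.

By Lemma 2.2, it suffices to extract from a long sequence $2k+2$ disjoint paths from $J$ to $I$ that meet the sides only at their ends, with pairwise interleaved ends. Two of these paths would lie in $\hat G'_0$, which is impossible.

By Ramsey's theorem, we may assume that $X(c_p)$ meets $Y(c_q)$ for no $p\ne q$, or for all $p<q$, or for all $p>q$. In the first case, join each $Y(c_p)$ to $X(c_p)$ by its link.

In the other cases, group the indices as $\{1,2\},\{3,4\},\dots$. In each group, follow the $Y$-path of one link until it meets the $X$-path of the other, and continue along the latter. Let $Q,Q'$ be two of the resulting dipaths, with ends $(\beta,\alpha)$ and $(\beta',\alpha')$, where $\beta<\beta'$.

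Suppose they share a vertex $w$. Then $\beta_J(w)\ge\beta'>\beta$, so $w$ lies on the $X$-part of $Q$. Hence $\alpha=\alpha_I(w)\le\alpha'$, which forces case (A). Since $\alpha_I(w)\ne\alpha'$, the vertex $w$ lies on the $Y$-part of $Q'$. This contradicts $(*)$ and proves the claim.

In case (B), Dilworth's theorem splits the pairs $(\alpha(c),\beta(c))$ into boundedly many chains. Lemmas 1.9(b) and 1.3 apply.

In case (A), consider the interval between $\alpha(c)$ and $\beta(c)$ in the merged order. By the claim, only boundedly many of these intervals can be pairwise disjoint. So boundedly many points pierce them all. Colour each link by a piercing point and by whether $\alpha(c)<\beta(c)$. The relation $\alpha(c)<\beta(c')$ is constant on each class, and Lemma 1.3 applies. ∎

A graph is *$k$-almost-embeddable* if, after deleting at most $k$ *apex* vertices, it has the following form. It consists of a graph drawn in a surface of Euler genus at most $k$ with at most $k$ boundary circles, together with a vortex on each circle as in Definition 2.1.

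The usual definition also allows vortex vertices that are not on the circle. Such a vertex can be placed on the circle next to a vertex whose bag contains it, with a copy of that bag.

**Theorem 6.2.** *Reachability is good for $k$-almost-embeddable hosts.*

*Proof.* For a fixed vertex $x$, the relation $u\to x\to v$ is a conjunction of unary conditions. So, by Lemma 1.11(b), we may delete boundedly many vertices at any time. Delete the apices. Enlarge the host so that its embedded part triangulates a surface with at least one boundary circle.

Take layers, with $L_0$ the set of vertices reachable from the boundary. All vortex edges lie in $L_0$. By Lemmas 1.12 and 1.11(b), it suffices to treat the digraph $G_i$ that retains only the arcs inside $L_i\cup L_{i+1}$. We keep the same host.

The embedded part has a spanning forest, rooted at the boundary vertices, whose root paths meet each layer in a single dipath. In $L_0$, take dipaths from the last boundary vertex visited. In later layers, use Lemma 1.12.

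The standard tree–cotree construction now gives boundedly many root paths and boundedly many further edges along which the surface cuts open to a disc. These root paths meet $L_i\cup L_{i+1}$ in boundedly many dipaths. Delete the following vertices:

- the ends of those dipaths and of the further edges;
- the branch vertices of the cut;
- the bags at the points where the cut meets a boundary circle;
- the first and last bag of each vortex.

Also discard the vertices outside $L_i\cup L_{i+1}$, which are isolated in $G_i$. Every remaining vortex edge lies within one arc of an original boundary circle, so the vortices concatenate into a single one.

Cutting gives a disc digraph $G'$ with boundedly many sides, namely the copies of the cut dipaths. It maps homomorphically onto what remains of $G_i$, and every remaining link lifts to it.

Consider a dipath between the images of $u$ and $v$. If it avoids the cut, it lifts to $G'$. Otherwise its first and last vertices on the cut give sides $I,J$ with $\alpha_I(u)\prec\beta_J(v)$. If $I=J$, acyclicity shows that $\alpha_I(u)$ is no later than $\beta_I(v)$ on that side. Then again $u\to v$ in $G'$.

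So reachability between the images is the union of reachability in $G'$ with boundedly many relations from Lemma 6.1. Apply Theorem 5.5. ∎

## 7. Excluding a minor

**Theorem 7.1** (Robertson and Seymour [RS]). *For every graph $H$ there is a $k$ such that every $H$-minor-free graph has a tree-decomposition of adhesion at most $k$ whose torsos are $k$-almost-embeddable.*

**Theorem 7.2.** *For every graph $H$ there is a constant $d_H$ such that reachability has dimension at most $d_H$ in every digraph whose underlying graph is $H$-minor-free. In particular, posets with $H$-minor-free cover graphs have bounded Boolean dimension.*

*Proof.* Contracting strong components preserves $H$-minor-freeness, so by Lemma 1.2 we may assume that $G$ is acyclic. Root a decomposition given by Theorem 7.1.

For each vertex $x$, add a leaf with bag $\{x\}$ below the highest node containing $x$, and identify $x$ with this leaf. Let $\sigma(s)$ be the adhesion set between a node $s$ and its parent. Number its elements $\sigma_1(s),\sigma_2(s),\dots$.

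Let $x\ne y$ have least common ancestor $t$, and let $s,s'$ be the children of $t$ above them. Then
$$x\to y\iff\exists i,j:\quad x\to\sigma_i(s),\quad\sigma_i(s)\to\sigma_j(s'),\quad\sigma_j(s')\to y.$$
For fixed $i,j$ we show that each of these three relations on $(x,y)$ is small.

*The middle relation.* Use the torso at $t$ as a host. Put an arc from $a$ to $b$ whenever they are adjacent in it and $a\to b$ in $G$. This digraph has the same reachability as $G$ on the bag of $t$.

Adhesion sets are cliques in the torso, so each child $s$ gives a link $(\sigma_i(s),\sigma_j(s))$. If only one of the two entries exists, repeat it, and record existence by unary conditions. By Theorem 6.2, the relation $\sigma_i(s)\to\sigma_j(s')$ on the children of $t$ is small. Lemma 1.4 combines these relations over all $t$.

*The outer relations.* By symmetry consider the first, and call it $O(x,y)$. Let $S$ be the set of vertices below some of the children of a node $t$.

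The *type* of $x\in S$ records the indices of the vertices it reaches in $\sigma(t)$, and in $\sigma(s)$ for the child $s$ above it. For $y\notin S$, the value $O(x,y)$ depends only on $y$ and the type of $x$. The value $O(y,x)$ depends only on $y$. So $S$ has at most $4^k$ classes of elements that are indistinguishable from outside $S$.

Refine the decomposition tree to a binary tree of such sets $S$. Going down this tree, refine the classes of each set into the classes of its two children. Classes of disjoint sets are homogeneous, so $O$ has twin-width at most $2\cdot4^k$. It is small by Theorem 1.6.

For a poset, apply the result to its cover graph, oriented upwards. ∎

**Corollary 7.3.** *Posets with planar cover graphs have bounded Boolean dimension. For every $H$, the $n$-vertex $H$-minor-free digraphs have reachability labels of $O(\log n)$ bits.*

*Proof.* For the first statement take $H=K_5$. For the second, label each vertex with its positions in the $d_H$ orders and with the truth table. ∎
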